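\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbf T}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\renewcommand{\O}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
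\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\title[Nonvanishing of twists for $\GL(2n)$]{Nonvanishing of twisted central $L$-values for $\GL(2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cohomological cuspidal representation of $\PGL(2n)$ over $\Q$ of symplectic type, whose Satake parameters are distinct at a set of primes of density one. We prove that $L(1/2,\pi\otimes\chi)\ne0$ for infinitely many Dirichlet characters $\chi$, and that the same $\chi$ can be used for any finite number of such $\pi$. The rank, the weight and the conductor are arbitrary, and $\pi$ need not be ordinary at any prime.

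The proof compares linear periods on $\GL(2n)$ with theta series on $\U(n+1,n+1)$, in order to bound the number of vanishing twists by the size of a Selmer group.
\end{abstract}

\maketitle

\section{Introduction}

Many theorems about periods of automorphic forms say that a period is nonzero exactly when a central $L$-value is. To use such a theorem one has to know that the $L$-value can be made nonzero, usually after twisting by a character. For $\GL(2n)$ this is an old problem, and the analytic methods for it have not gone past degree four.

Here we solve it in every rank for cohomological representations of symplectic type over $\Q$, under a mild hypothesis which is expected always to hold in one of its two forms. We do not estimate any average of $L$-values. We show instead that many vanishing twists would force a large Selmer group, and we choose the twists so that this Selmer group is small.

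\subsection{Background}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_{2n}(\A_\Q)$ of symplectic type, so that $L(s,\pi,\Lambda^2)$ has a pole at $s=1$. By Friedberg and Jacquet \cite{FJ}, the period of $\pi$ over $\GL_n\times\GL_n$ against $\chi(\det h_1/\det h_2)$ is nonzero if and only if $L(1/2,\pi\otimes\chi)\neq0$. The Guo--Jacquet conjecture, studied by Feigon, Martin and Whitehouse \cite{FMW}, relates periods over $\GL_n$ of a quadratic field to $L(1/2,\pi)L(1/2,\pi\otimes\eta)$ in the same way. These results leave open whether there is a single $\chi$ with $L(1/2,\pi\otimes\chi)\ne0$.

Such a Dirichlet character is expected to exist for every cuspidal representation of $\GL(N)$. This was proved by Rohrlich \cite{Ro} for $N=2$, by Luo \cite{Luo} for $N=3$, and by Radziwi\l\l\ and Yang \cite{RY} for $N=4$. For larger $N$, the results of Barthel--Ramakrishnan \cite{BR} and Luo stay away from the center.

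Suppose now that $\pi$ is cohomological, i.e., regular algebraic. The question is then whether the cohomology classes of $\pi$ are detected by the modular symbols of Ash and Ginzburg \cite{AG}. Dimitrov, Januszewski and Raghuram \cite{DJR} answered it when $\pi$ is ordinary at some prime and has a critical point other than $1/2$; see also \cite{Jan,Wi}. Their method transports the nonvanishing of a noncentral value along a $p$-adic $L$-function. It says nothing when $1/2$ is the only critical point, as happens for trivial coefficients and for the odd symmetric powers of an elliptic curve.

\subsection{Main results}
We consider two conditions on a regular algebraic $\pi$.

\begin{itemize}
\item[(D)] The Satake parameters of $\pi_q$ are pairwise distinct for a set of primes $q$ of density one.
\item[(I)] The $p$-adic Galois representations attached to $\pi$ are irreducible for a set of primes $p$ of density one.
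\end{itemize}

Condition (D) holds whenever the algebraic monodromy group of $\pi$ is connected. Condition (I) is conjectured for every $\pi$, and is a theorem of Feng and Whitmore \cite{FW} when $n$ is prime to $14$.

\begin{thm}\label{thm:main}
For $1\le i\le t$, let $\pi_i$ be a regular algebraic cuspidal representation of $\PGL_{2n_i}(\A_\Q)$ of symplectic type. Assume that they all satisfy \textup{(D)}, or that they all satisfy \textup{(I)}. Let $S_0$ be a finite set of primes. Then for large $X$ there are $\gg X/\log X$ even primitive Dirichlet characters $\chi$ of conductor at most $X$ such that $\chi(q)=1$ for $q\in S_0$ and
\[
L(1/2,\pi_1\otimes\chi)\cdots L(1/2,\pi_t\otimes\chi)\ne0 .
\]
\end{thm}

This follows from a more precise statement, in which almost every member of a family is nonvanishing.

\begin{thm}\label{thm:family}
Under the same hypotheses there are a prime $p$, a Dirichlet character $\xi$ and a constant $\lambda$ with the following property. For every $m\ge1$ there is a set of primes $\ell\equiv1\bmod p^m$, of positive density, for which all but at most $\lambda$ of the $p^m$ characters $\chi$ modulo $\ell$ with $\chi^{p^m}=1$ satisfy $\prod_iL(1/2,\pi_i\otimes\xi\chi)\ne0$.
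\end{thm}

\begin{cor}\label{cor:main}
In each of the following cases the stated value is nonzero for infinitely many Dirichlet characters $\chi$.
\begin{enumerate}
\item $L(1/2,\pi\otimes\chi)L(1/2,\pi\otimes\eta\chi)$, where $\pi$ is as in Theorem \ref{thm:main} and $\eta$ is any quadratic character.
\item $L(1/2,\pi\otimes\chi)$, where $\pi$ is any regular algebraic cuspidal representation of $\PGL_{2n}(\A_\Q)$ of symplectic type with Iwahori-fixed vectors at every prime, for instance one of level one.
\item $L(1/2,\Sym^{2n-1}f\otimes\chi)$, where $n\geq 1$ and $f$ is any non-CM newform of even weight and trivial character.
\end{enumerate}
\end{cor}

\subsection{Outline of method}
Take $t=1$ and let $V$ be the $p$-adic representation of $\pi$. Let $\Gamma$ be the cyclic group of order $p^m$ in Theorem \ref{thm:family}, and let $d$ be the number of its characters with $L(1/2,\pi\otimes\xi\chi)=0$. We want to bound $d$ independently of $m$.

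The twists $\pi\otimes\xi\chi$ are not self-dual. However, $\xi$ has $2$-power order, so there is an abelian CM field $K$ over which they all become the same self-dual representation $\Pi$. We descend $\Pi$ to a definite unitary group and take the theta lift $\Theta$ to $\U(n+1,n+1)$. This holomorphic form has Galois representation $(V\otimes\xi)\oplus1\oplus\eps$, where $\eps$ is the cyclotomic character. Its constant term is the theta lift to $\U(n,n)$, which vanishes when $d\geq 1$.

To see the size of $d$, we twist by anticyclotomic characters $\psi$ of an imaginary quadratic field $E\subset K$, ramified at auxiliary primes congruent to $1$ modulo $p^r$. As $r\to\infty$ these characters form a family with a parameter $u$. The constant term becomes a power series $c(u)$, and the Rallis inner product formula reads
\begin{equation}\label{eq:outline}
|c(\psi)|^2=C\prod_{\mu\in\Gal(K/E)^\wedge}L(1/2,\pi_E\otimes\xi\mu\psi).
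\end{equation}
Linear periods show that each factor on the right is itself a power series in $u$, and at least $2d$ of them vanish at $u=0$. So the family of theta series is cuspidal modulo $u^d$ (Sections \ref{sec:periods} and \ref{sec:theta}).

In Sections \ref{sec:family} and \ref{sec:galois} we deform this cusp form in the weight and obtain $d$ independent Selmer classes for $V\otimes\xi\otimes\Q_p[u]/(u^d)$ over $K$. In Section \ref{sec:selmer} we use the Chebotarev density theorem to choose $\ell$ and the auxiliary primes so that the dimension of this Selmer group is bounded independently of $m$ and $d$.

\subsection{Further remarks}
Several ideas come from earlier work. Skinner--Urban \cite{SU} and Bella\"iche--Chenevier \cite{BC}, following Ribet and Wiles, produced Selmer classes from central zeros by deforming nontempered forms; see also \cite{Wan}. Our treatment of crystalline periods goes back to Kisin \cite{Ki} and \cite{BC}. Mazur and Rubin \cite{MR} used auxiliary primes to keep Selmer groups from growing in cyclic extensions. Kriz and Nordentoft \cite{KN} interpolated $L$-values over such primes in order to pass from one nonvanishing twist to many. The passage to the limit in $r$ is Taylor--Wiles patching, in the form with ultrafilters used in \cite{Sch,Pan}. The new point is to use \eqref{eq:outline} to turn many zeros of non-self-dual $L$-functions into a zero of high order of one self-dual family.

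The theorems do not cover noncohomological $\pi$, and they do not produce quadratic characters. Conditions (D) and (I) are used only in Lemma \ref{lem:p}. We work over $\Q$ because we need Leopoldt's conjecture for $K$.

\section{Notation}\label{sec:notation}

All $L$-functions are without their archimedean factors. We may assume that the $\pi_i$ are distinct. For a prime $p$ and an isomorphism $\iota:\overline\Q_p\cong\C$, let $V_i$ be the representation of $G_\Q$ attached to $\pi_i$ \cite[Theorem 2.1.1]{BLGGT}. We normalize all Galois representations so that the eigenvalues of an arithmetic Frobenius at $v$ are $q_v^{1/2}$ times the Satake parameters. Then $V_i$ is pure of weight $-1$ and $V_i\cong V_i^*(1)$. Hodge--Tate weights are the jumps of the de Rham filtration. Thus $\eps$ has Hodge--Tate weight $-1$ and crystalline Frobenius $\varphi=p^{-1}$, and $V_i$ has $n_i$ negative Hodge--Tate weights.

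\begin{lem}\label{lem:p}
There is a prime $p>2\max n_i+3$, at which the $\pi_i$ are unramified, such that
\begin{enumerate}
\item each $V_i$ comes from a $\Z_p$-lattice $T_i$, and the $\overline T_i=T_i/pT_i$ are absolutely irreducible and pairwise nonisomorphic;
\item $\varphi$ has distinct eigenvalues on each $D_\cris(V_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume (D). By \cite[Theorem 1.7]{PT} there is a Galois CM field $M$, containing the Hecke fields, such that the $V_i$ are irreducible for all $p$ whose Frobenius in $M$ is complex conjugation, outside a set of density zero. These $p$ split in the Hecke fields, which are totally real. Condition (D) gives (2) outside a set of density zero.

Assume (I). Take $p$ split in the Hecke fields and in the fields cut out by the component groups of the monodromy groups. By regularity and Sen's theorem, the identity components contain elements with distinct eigenvalues (see the proof of \cite[Lemma 5.3.1]{BLGGT}). So (2) again holds outside a set of density zero.

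In both cases \cite[Proposition 5.3.2]{BLGGT} gives residual irreducibility outside a set of density zero. Since the traces lie in $\Z_p$, the representations are then defined over $\Z_p$. The reductions are distinct for large $p$.
\end{proof}

Fix such a $p$ and regard the $V_i$ as $\Q_p$-vector spaces. Enlarge $S_0$ to contain $2$, $p$ and the primes where some $\pi_i$ ramifies. Choose $s\geq2$ with $2^s\nmid p+1$. Then $-1$ is not a power of $p$ modulo $2^s$. Choose a prime $q_0\notin S_0$ which splits completely in $\Q(\mu_{2^{s+1}},q^{1/2^s}:q\in S_0)$, and let $\xi$ be a character of conductor $q_0$ and order $2^s$. It is even, and $\xi(q)=1$ for $q\in S_0$.

Choose distinct primes $q_1,q_2,q_3$, congruent to $-1$ modulo $4q_0\prod_{q\in S_0}q$, such that $q_{i+1}$ splits in $\Q(\sqrt{-q_i})$ for $i=1,2$ and $q_1$ splits in $\Q(\sqrt{-q_3})$. Put $S=S_0\cup\{q_0,q_1,q_2,q_3\}$ and
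\[
E=\Q(\sqrt{-q_1}),\qquad F_0=\overline\Q^{\ker\xi^2}(\sqrt{q_1q_2},\sqrt{q_1q_3}),\qquad K_0=F_0E .
\]
Then $K_0/F_0$ is unramified at all finite places, $S_0$ splits completely in $K_0$, and each prime of $S$ splits in an imaginary quadratic subfield of $K_0$. On $G_{K_0}$ the character $\xi$ is quadratic. We write $T_{i,\xi}$ and $V_{i,\xi}$ for the twists by it. Fix an element $g_0$ of a pro-$2$ subgroup of inertia at $q_0$ with $\xi(g_0)=-1$.

Call a prime $\ell\notin S$ \emph{$r$-admissible} if $\ell\equiv1\bmod p^r$, $\xi(\ell)=-1$, and $\ell$ splits completely in $K_0$ and in the fields cut out by the $\overline T_i$.

We identify $\Z_p[\Z/p^r]$ with $\Z_p[u]/((1+u)^{p^r}-1)$. If $Y$ is a module over this ring and $a$ is a Galois character with values in $\Z/p^r$, then $Y(a)$ is $Y$ with the action $(1+u)^a$. Complex conjugation is $\mathsf c$, and a character $a$ of $G_E$ is anticyclotomic if $a^{\mathsf c}=-a$.

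\section{Selmer groups}\label{sec:selmer}

In this section we choose all of the auxiliary primes. Nothing automorphic is used.

\subsection{Generalities}
Put $\F=\F_p(\mu_{2^s})$. For $k=\Q$ or $E$, let $\mathcal X_k$ be the set of characters $G_k\to\F^\times$ which restrict to $\xi$ on $G_{K_0}$. Let $\mathcal T$ be either $T_{i,\xi}$, over a field $k$ containing $K_0$, or the twist of $T_i$ by the Teichm\"uller lift of some $\chi\in\mathcal X_k$. Let $Y$ be a finite $\Z_p$-module on which $G_k$ acts through a $p$-extension which is split at $S$ and ramified only at $1$-admissible primes. At such a prime, Frobenius acts by $-1$ on all constituents of $\mathcal T\otimes Y$ and of its Cartier dual, so the local cohomology vanishes in all degrees.

Define $\Sel(k,\mathcal T\otimes Y)$ to be the group of classes which are unramified outside $S$ and lie in the image of $H^1_f(k_v,\mathcal T)\otimes Y$ for $v$ above $S$. Here $H^1_f(k_v,\mathcal T)$ is the Bloch--Kato subgroup. For $v\nmid p$ it is all of $H^1(k_v,\mathcal T)$, by purity. These conditions are also the preimages of the divisible Bloch--Kato conditions under any embedding of $Y$ in a sum of copies of $\Q_p/\Z_p$. Since $H^0(k,\mathcal T\otimes Y)=0$, it follows that
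\begin{equation}\label{eq:control}
Y\longmapsto\Sel(k,\mathcal T\otimes Y)\quad\text{is left exact.}
\end{equation}
If $pY=0$ and $k=\Q$ or $E$, then Shapiro's lemma and the Greenberg--Wiles formula give
\begin{equation}\label{eq:GW}
\begin{split}
\Sel(K_0,\overline T_{i,\xi}\otimes Y)\otimes\F&=\bigoplus_{\chi\in\mathcal X_k}\Sel(k,\overline T_i\otimes\chi\otimes Y),\\
\dim\Sel(k,\overline T_i\otimes\chi\otimes Y)&=\dim\Sel(k,\overline T_i\otimes\chi^{-1}\otimes Y^\vee).
\end{split}
\end{equation}
In the second formula the contribution $n_i[k:\Q]\dim Y$ at $p$ cancels the one at infinity.

On inertia at $q_0$, each $\chi\in\mathcal X_k$ is an odd power of $\xi$. So its values generate $\F$, and $\chi^{-1}$ is not of the form $\chi^{p^j}$. Choose representatives for $\mathcal X_k$ modulo $\chi\sim\chi^{\pm p^j}$. Below, $W$ runs over the modules $\overline T_i\otimes\chi$ with $\chi$ a representative, and $W^*=\overline T_i\otimes\chi^{-1}$.

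\subsection{Prescribing an obstruction}
Fix a finite set of primes $\Sigma\supset S$ and an abelian field $K\supset K_0$ on which $g_0$ acts trivially. We may enlarge $\Sigma$, and we assume that the primes above it generate the class group of $k$. Suppose $\ell$ splits completely in $k(\mu_{p^r},(\O_{k,\Sigma}^\times)^{1/p^r})$, and let $\mathfrak l\mid\ell$. Class field theory gives a character $a_{\mathfrak l}:G_k\to\Z/p^r$ which is totally ramified at $\mathfrak l$, unramified elsewhere, and trivial at the places above $\Sigma$. Put $a_\ell=a_{\mathfrak l}$ if $k=\Q$, and $a_\ell=a_{\mathfrak l}-a_{\mathfrak l}^{\mathsf c}$ if $k=E$.

We consider two cases. If $k=\Q$, put $a_1=0$ and $b=1$. If $k=E$, let $a_1=a_{\ell_1}$ for an $r$-admissible prime $\ell_1$, and let $b$ be a power of $p$ with $2b\le p^r$. Put $R=\F[u]/(u^b)$, $R'=\F[u]/(u^{2b})$, and
\[
M_W=W\otimes_\F R(a_1),\quad M_W^*=W^*\otimes_\F R(-a_1),\quad S_W=\Sel(k,M_W),\quad S_W^*=\Sel(k,M_W^*).
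\]
There is a perfect pairing $\langle\,,\rangle:M_W\times M^*_W\to R(1)$. If $k=E$, then $\mathsf c$ acts on these four modules. The action is semilinear for the involution $x\mapsto\bar x$ of $R$ which inverts $1+u$.

\begin{lem}\label{lem:obstruction}
For each $W$, let $B_W:S_W\times S_W^*\to R$ be a sum of products of $R$-linear forms. There is a set of $r$-admissible primes $\ell$ split in $K$, of positive density, for which $a_\ell$ is defined and has the following property. Suppose that $\alpha\in S_W$ lifts to $\Sel(k,W\otimes R'(a_1+ba_\ell))$ and that $\beta\in S_W^*$ lifts to $\Sel(k,W^*\otimes R'(-a_1))$. Then
\[
B_W(\alpha,\beta)=0\quad\text{if }k=\Q,\qquad B_W(\alpha,\beta)=\overline{B_W(\mathsf c\alpha,\mathsf c\beta)}\quad\text{if }k=E .
\]
\end{lem}

\begin{proof}
Represent the elements of all the $S_W$ and $S_W^*$ by cocycles. The class of $\alpha\cup\beta$ in $H^2(k,R(1))$ is locally trivial, so $\alpha\cup\beta=df$ for a cochain $f=f_{\alpha,\beta}$. Enlarge $\Sigma$ so that $a_1$ and these finitely many cochains factor through a finite extension unramified outside $\Sigma$. Let $k'$ be the compositum of $K$, the Kummer field above, and the fields cut out by $\xi$, $a_1$ and the $\overline T_i$. The element $g_0$ is central in $\Gal(k'/\Q)$ and acts by $-1$ on $M_W$ and $M_W^*$. Hence restriction to $G_{k'}$ is injective on $S_W$ and $S_W^*$.

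We claim that evaluation gives a surjection
\begin{equation}\label{eq:eval}
G_{k'}\longrightarrow\bigoplus_W\Hom_R(S_W,M_W)\oplus\Hom_R(S_W^*,M_W^*).
\end{equation}
The fields cut out by the $\overline T_i$ are ramified only in $S_0$. So they are linearly disjoint from the field cut out by $\mathcal X_k$ and $a_1$. By Burnside's theorem and our choice of representatives, $\F_p[G_k]$ therefore surjects onto $\prod_W\End_R(M_W)\times\End_R(M_W^*)$. The image of \eqref{eq:eval} is a module over this algebra. It is thus a direct sum of terms $Z\otimes_RM_W$ and $Z^*\otimes_RM_W^*$, with $Z\subset\Hom_R(S_W,R)$ and $Z^*\subset\Hom_R(S_W^*,R)$. These submodules separate points, and $R$ is self-injective, so they are everything. This proves the claim.

If $g\in G_{k(\mu_p)}$ acts by $-1$ on $M_W$, put $e=-\alpha(g)/2$ and
\[
I(g)=f(g)-\langle e,\beta(g)\rangle\in R(1).
\]
On the closed subgroup generated by $g$ we have $\alpha=de$, so $f-e\cup\beta$ is a homomorphism there. In particular $I(g_0)=I(\mathsf cg_0\mathsf c)=0$, since these elements generate pro-$2$ groups. If $y$ is in the commutator subgroup of $G_{k'}$, then $I(gy)=I(g)+f(y)$. For $x_1,x_2\in G_{k'}$ we have
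\[
f([x_1,x_2])=\langle\alpha(x_2),\beta(x_1)\rangle-\langle\alpha(x_1),\beta(x_2)\rangle .
\]
Fix a generator of $\mu_p$. By \eqref{eq:eval} there is a product $y$ of commutators such that $g=g_0y$ satisfies $I(g)=B_W(\alpha,\beta)$ for all $W,\alpha,\beta$. If $k=E$, then also $I(\mathsf cg\mathsf c)=-\overline{B_W(\mathsf c\alpha,\mathsf c\beta)}$. Let $\mathfrak l$ be any prime of degree one with Frobenius $g$ in a finite Galois extension of $\Q$ which contains $k'$ and over which all of our cochains are defined. Then $\ell$ is $r$-admissible and split in $K$, and $a_\ell$ is defined.

Write $a$ for $a_\ell$ modulo $p$, so that $(1+u)^{ba_\ell}=1+au^b$ in $R'$. Let $\tilde\alpha,\tilde\beta$ be cocycles representing the given lifts and reducing to $\alpha,\beta$. Their cup product has values in $R'(1)$ twisted by $1+au^b$. Write it as $\alpha\cup\beta+u^b\delta$, using the $\F$-linear splitting $R'=R\oplus u^bR$. Then $\delta-a\cup f$ is a $2$-cocycle with values in $R(1)$, and the sum of its local invariants is zero.

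Above $\Sigma$ we have $a=0$, and the invariant vanishes because the local conditions are orthogonal. Outside $\Sigma$ and $\ell$ the cocycle is unramified. At a place above $\ell$ we have $\tilde\alpha=d\tilde e$, so $\tilde\alpha\cup\tilde\beta=d(\tilde e\cup\tilde\beta)$. The local class is then $a\cup(e\cup\beta-f)$. Since $a$ is ramified, the invariant at $\mathfrak l$ is $\kappa I(g)$ for some $\kappa\in\F_p^\times$. If $k=E$, the invariant at $\mathsf c\mathfrak l$ is $\kappa I(\mathsf cg\mathsf c)$, because $\mathsf c$ acts by $-1$ both on $a$ and on $\mu_p$. The lemma follows.
\end{proof}

\subsection{Choice of the primes}
Put $\lambda_0=\sum_i\dim\Sel(K_0,\overline T_{i,\xi})$, $b_0=p^{\lambda_0+1}$ and $\lambda_1=2b_0\lambda_0$.

\begin{prop}\label{prop:primes}
\begin{enumerate}
\item For every $m\geq1$ there is a set of $m$-admissible primes $\ell$, of positive density, such that $S$ splits completely in the subfield $F_1\subset\Q(\mu_\ell)$ of degree $p^m$, and $\dim\Sel(K_0F_1,\overline T_{i,\xi})\le\lambda_0$ for all $i$.
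\item Let $\Sigma$ and $K$ be as above, and suppose $p^r\geq2b_0$. There are $r$-admissible primes $\ell_1,\ell_2\notin\Sigma$ split in $K$, and an anticyclotomic surjection $a:G_E\to\Z/p^r$, with these properties. The character $a$ is unramified outside $\ell_1\ell_2$ and trivial above $\Sigma$. Each inertia group above $\ell_1\ell_2$ has image of index at most $b_0$. Finally, $\dim\Sel(K_0,\overline T_{i,\xi}\otimes\F_p[\Z/p^r](a))\le\lambda_1$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $Y=\F[u]/(u^{p^r})$. By \eqref{eq:control}, the Selmer group with coefficients $\F[u]/(u^e)$ is the $u^e$-torsion in the one with coefficients $Y$. Under this identification, reduction from $R'$ to $R$ is multiplication by $u^b$.

(1) Take $k=\Q$ and $r=m$. By \eqref{eq:GW} we can choose every $B_W$ to be perfect. Every $\beta$ lifts, so Lemma \ref{lem:obstruction} shows that no nonzero $\alpha$ does. Hence $\Sel(\Q,W\otimes Y(a_\ell))$ is killed by $u$, and equals $\Sel(\Q,W)$. Now apply \eqref{eq:GW} and Shapiro's lemma.

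(2) Take $k=E$. Choose $\ell_1$ with Frobenius $g_0$, and put $a_1=a_{\ell_1}$. The modules $\Sel(E,W\otimes Y(a_1))$ have at most $\lambda_0$ cyclic summands in total. So there is $b\in\{p,p^2,\dots,b_0\}$ such that no summand has length in $[b,2b)$. The dual Selmer groups have summands of the same lengths, by \eqref{eq:GW} applied to each $\F[u]/(u^e)$.

Let $P\subset S_W$ be the image of $\Sel(E,W\otimes R'(a_1))$, and define $P^*\subset S_W^*$ in the same way. These are free $R$-modules of the same rank, stable under $\mathsf c$, and $P$ has a complement killed by $u^{b-1}$. Choose linear forms $x_j$ on $S_W$ and $y_j$ on $S_W^*$ which are eigenvectors for $\mathsf c$ and restrict to bases of the duals of $P$ and $P^*$. This is possible because $p$ is odd. Put $B_W=\sum z_jx_jy_j$. Here $z_j$ is $1$ or $(1+u)-(1+u)^{-1}$, chosen so that
\[
\overline{B_W(\mathsf c\alpha,\mathsf c\beta)}=-B_W(\alpha,\beta).
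\]

Let $\ell_2$ be given by Lemma \ref{lem:obstruction}, and put $a=a_1+ba_{\ell_2}$. If $\alpha$ lifts to $\Sel(E,W\otimes R'(a))$, then $B_W(\alpha,P^*)=0$. So $x_j(u\alpha)=0$ for all $j$. The common kernel of the $x_j$ is a complement to $P$, and $b\ge2$, so $u^{b-1}\alpha=0$. It follows that $\Sel(E,W\otimes Y(a))$ is killed by $u^{2b-1}$. Its dimension is then at most $2b\dim\Sel(E,W)$, and \eqref{eq:GW} finishes the proof.
\end{proof}

\begin{cor}\label{cor:length}
Let $K=K_0F_1$ with $F_1$ as in \textup{(1)}, and let $a$ be as in \textup{(2)}. Let $d\geq1$ and $A=\Z_p[u]/(u^d)$. There is a constant $C$, independent of $j$ and $r$, such that for $r$ large in terms of $j$ and $d$,
\[
\operatorname{length}\Sel\bigl(K,T_{i,\xi}\otimes(A/p^j)(\pm a)\bigr)\le\lambda_0\lambda_1j+C .
\]
\end{cor}

\begin{proof}
Let $\gamma$ generate $\Gamma=\Gal(K/K_0)$. By (1), the Pontryagin dual of $\varinjlim_j\Sel(K,T_{i,\xi}/p^j)$ is generated by $\lambda_0$ elements over $\Z_p$. So it is killed by $P(\gamma)$ for a monic polynomial $P$ of degree $\lambda_0$. By \eqref{eq:control}, $P(\gamma)^d$ kills the group in the statement. The $\Gamma$-invariant $p$-torsion of that group is $\Sel(K_0,\overline T_{i,\xi}\otimes(A/p)(\pm a))$, which has dimension at most $\lambda_1$ by (2). Its dual is therefore a quotient of $(\Z_p[\Gamma]/(P(\gamma)^d,p^j))^{\lambda_1}$. Since $\Q_p[\Gamma]$ is reduced, $\Z_p[\Gamma]/(P(\gamma)^d)$ has rank at most $\lambda_0$.
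\end{proof}

\section{Linear periods}\label{sec:periods}

From here until Section \ref{sec:main} we fix one $\pi=\pi_i$, drop the index $i$, and put $N=2n$. Fix $m$, $\ell$ and $F_1$ as in Proposition \ref{prop:primes}(1), and put $F=F_0F_1$ and $K=FE$. Let
\[
d=\#\{\chi\in\Gal(F_1/\Q)^\wedge:\ L(1/2,\pi\otimes\xi\chi)=0\},\qquad A=\Z_p[u]/(u^d).
\]
We assume that $d\geq1$. Constants may depend on all of these choices, but never on $r$.

Fix a prime $q_4\notin S$ which splits completely in $K$ and is a primitive root modulo $p$, and put $\Sigma=S\cup\{\ell,q_4\}$. For each large $r$, let $Q_r=\{\ell_1,\ell_2\}$ and $a_r:G_E\to\Delta_r=\Z/p^r$ be as in Proposition \ref{prop:primes}(2). We view characters $\psi$ of $\Delta_r$ as Hecke characters of $E$. Call $\psi$ \emph{ramified} if its order exceeds $b_0$. It is then ramified at all four places above $Q_r$.

Fix a nonprincipal ultrafilter $\mathfrak F$ on the set of $r$. The phrase ``almost all $r$'' refers to $\mathfrak F$. Let $\O\subset\overline\Q_p\cong\C$ be the ring of integers in a sufficiently large finite extension of $\Q_p^{\mathrm{ur}}$. A sequence $(x_r)$ is \emph{bounded} if $x_r\in p^{-C}\O[\Delta_r]$ for some $C$. A bounded sequence has a limit
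\[
x_\infty\in\O_\infty[[u]][1/p],\qquad \O_\infty=\varprojlim_j\prod\nolimits_{\mathfrak F}\O/p^j ,
\]
where $\prod_{\mathfrak F}$ denotes the ultraproduct. The ring $\O_\infty$ is a discrete valuation ring. The element
\[
\nu_r=\frac{(1+u)^{p^r}-1}{(1+u)^{b_0}-1}
\]
has limit $0$, and generates the ideal of elements which vanish at all ramified $\psi$. So $x_\infty$ depends only on the values $\psi(x_r)$ for ramified $\psi$.

\begin{prop}\label{prop:L}
Let $\chi$ be a Dirichlet character unramified outside $\Sigma$. There is a bounded sequence $(\cL_{\chi,r})$ with $\psi(\cL_{\chi,r})=L(1/2,\pi_E\otimes\chi\psi)$ for all ramified $\psi$. If $L(1/2,\pi_E\otimes\chi)=0$, then $u$ divides $\cL_{\chi,\infty}$.
\end{prop}

\begin{proof}
Since $\pi$ is unramified at $q_1$, the base change $\pi_E$ is cuspidal. It is of symplectic type. Put $H'=\GL_n\times\GL_n$. By \cite{FJ}, the $H'$-period of $\phi\in\pi_E$ against $\mu(\det h_1/\det h_2)$ is the value at $s=1/2$ of the product of the integrals
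\[
Z_v(s,\phi_v,\mu_v)=\int_{\GL_n(E_v)}\mathcal S_{\phi_v}(\diag(g,1))\,\mu_v(\det g)|\det g|^{s-1/2}\,dg ,
\]
where $\mathcal S_{\phi_v}$ is the Shalika function. Each $Z_v$ is a holomorphic multiple of the local $L$-factor. It equals that factor for a suitable $\phi_v$, and for unramified data. Choose the finite part $\phi_f$ to be spherical outside $\Sigma$, with $Z_v(s,\phi_v,\chi_v)=L(s,\pi_{E,v}\otimes\chi_v)$ for all finite $v$.

At both complex embeddings the coefficient system of $\pi_E$ has highest weight of the form $(w_1,\dots,w_n,-w_n,\dots,-w_1)$, so it has an $H'$-invariant linear form. By the nonvanishing of archimedean modular symbols proved in \cite{JST}, $\phi_f$ then gives a compactly supported cohomology class $\omega$ with the following property. Let $g\in\GL_N(\A_{E,f})$, let $\mu$ have finite order, and let $J'\subset H'(\A_{E,f})$ be a neat level fixing $g\phi_f$ and $\mu$. Then the integral of $g\omega$ against $\mu$ over the locally symmetric space of $H'$ of level $J'$ is
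\begin{equation}\label{eq:symbol}
C_0\vol(J')^{-1}\prod_{v<\infty}Z_v(s,g_v\phi_v,\mu_v)\Big|_{s=1/2},
\end{equation}
where $C_0\neq0$ is independent of $g$, $\mu$ and $J'$. After scaling, $\omega$ is integral for a fixed $p$-adic lattice in the coefficient system. If $g_p=1$ and $J'_p$ is fixed, the integrals of $g\omega$ over the connected components therefore lie in $p^{-C}\O$.

At a place $v$ above $\ell'\in Q_r$, take $g_v=\left(\begin{smallmatrix}1&1/\ell'\\0&1\end{smallmatrix}\right)$ in $n\times n$ blocks, and $J'_v=\{h_1\equiv h_2\bmod \ell'\}$. At the other places take $g_v=1$ and a fixed level, maximal outside $\Sigma$. Sum the integrals over the components, weighted by $\chi$ and by the class of $\det h_1/\det h_2$ in $\Delta_r$. This gives a bounded sequence whose value at $\psi$ is \eqref{eq:symbol} with $\mu=\chi\psi$.

The subgroup $J'_v$ has index $|\GL_n(\F_{\ell'})|$. Multiplying $Z_v$ by this index inserts into the spherical integral the factor
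\[
\sum_{x\in\GL_n(\F_{\ell'})}\psi_v(\det x)\,\mathbf e_v(\tr(gx)/\ell'),
\]
where $\mathbf e_v$ is the additive character and $g$ is now the variable of integration. The spherical Shalika function is supported on integral $g$. If $\psi_v$ is ramified, the sum vanishes unless $g$ is invertible modulo $\ell'$. The integral is then the Gauss sum of $\GL_n(\F_{\ell'})$, namely $\ell'^{\,n(n-1)/2}\tau(\psi_v)^n$. Since $\psi$ is anticyclotomic and of odd order, $\tau(\psi_v)\tau(\psi_{\mathsf cv})=\ell'$. Dividing our sequence by a constant and by the $p$-adic unit $(\ell_1\ell_2)^{n^2}$ gives $\cL_{\chi,r}$. Its value at the trivial character is a multiple of $L(1/2,\pi_E\otimes\chi)$, which gives the last assertion.
\end{proof}

\section{Theta series}\label{sec:theta}

\subsection{A cusp form of low weight}
Every nontrivial character of $\Gal(K/\Q)$ is ramified at a prime outside $S_0$. Hence $\Pi=\pi_K\otimes\xi$ is cuspidal, and $\overline T_\xi$ is absolutely irreducible on $G_K$. The representation $\Pi$ is self-dual and conjugate self-dual, and it is ramified only at places split over $F$.

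Since $K/F$ is unramified at all finite places and $[F:\Q]$ is even, there is a positive definite Hermitian space $\mathbf V$ of dimension $N$ over $K$ with a self-dual lattice. Put $H=\U(\mathbf V)$. By \cite[Th\'eor\`eme 5.4]{Lab}, $\Pi$ is the base change of an automorphic representation $\sigma$ of $H$ which is spherical at the inert places. It is tempered at the split places.

Let $\theta_j$ be the theta lift from $H$ to the quasi-split group $\U(j,j)$, with trivial splitting characters. At a split place the local lifts of $\sigma_v$ for $j=n$ and $j=n+1$ are $\sigma_v^\vee$ and the induced representation $\sigma_v^\vee\times\1_{\GL_2}$, and the lifts for $j<n$ vanish \cite{Mi}. At an inert place the lifts for $j\geq n$ are spherical. At a real place $\sigma_v$ has highest weight $(w_1,\dots,w_n,-w_n,\dots,-w_1)$. Put $x_i=w_i+n-i+\frac12$. By \cite{KV}, the lift for $j=n$ is a holomorphic discrete series. The lift for $j=n+1$ is a lowest weight module with parameter
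\begin{equation}\label{eq:HC}
(x_1,\dots,x_n,-\tfrac12;\ \tfrac12,-x_n,\dots,-x_1).
\end{equation}

As $d\geq1$, we have $L(1/2,\Pi)=0$. So $\theta_n(\sigma)=0$ by the Rallis inner product formula, and $\theta_{n+1}(\sigma)$ is cuspidal. A cuspidal lift to $\U(n+1,n+1)$ is nonzero if $L(3/2,\Pi)\ne0$ and the local zeta integrals are nonzero \cite{GQT,Ya}. At the finite places, and at the real places since $H$ is compact there, the latter means that the local lifts are nonzero. Thus $\theta_{n+1}(\sigma)\neq0$.

Put $G=\U(n+1,n+1)$. We choose a level $J=\prod J_v\subset G(\A_{F,f})$ as follows. Where $\Pi$ is unramified, $J_v$ is hyperspecial. At the other places we use the newform theory of \cite[Theorem 1.1]{AKY}. It provides $J_v\subset\GL_{N+2}(\O_v)$ which fixes a nonzero vector of $\sigma_v^\vee\times\1_{\GL_2}$, and such that
\begin{equation}\label{eq:conductor}
\text{every irreducible $\tau$ with $\tau^{J_v}\neq0$ has conductor at most that of $\sigma_v$.}
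\end{equation}
Let $\Theta=\theta_{n+1}(\phi,\Phi)\neq0$ be a vector-valued holomorphic cusp form of level $J$. We take the algebraic modular form $\phi\in\sigma$ and the finite Schwartz function $\Phi$ to have algebraic values, and to be standard at $p$ and outside $\Sigma$.

\subsection{A family of theta series}
The character $a_r$ gives a character $h\mapsto[\det h]$ of $H(F)\backslash H(\A_F)$ with values in $\Delta_r$, trivial above $\Sigma$. A place $v$ of $F$ above $Q_r$ is split in $K$, and there we realize the Weil representation on functions of $(x,y)\in M_N(F_v)\times M_{N\times2}(F_v)$. Replace $\Phi_v$ by
\[
\Phi^0_v(x)\,1_{M_{N\times2}(\O_v)}(y),\qquad \Phi_v^0(x)=[\det x]^{\pm1}1_{\GL_N(\O_v)}(x).
\]
The sign is chosen so that $[\det h]\,\omega(h)\Phi^0_v=\Phi^0_v$ for $h\in\GL_N(\O_v)$. Call the resulting Schwartz function $\Phi_r$, and put
\[
\Theta_r=\theta_{n+1}(\phi\otimes[\det],\Phi_r).
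\]
This is a holomorphic form with coefficients in $\C[\Delta_r]$.

Let $J_r^0\subset J$ consist of the elements which are block upper triangular of type $(N,2)$ modulo each $v$ above $Q_r$. Then $\Theta_r$ transforms under $J_r^0$ by a character $J_r^0\to\Delta_r$, given by the determinants of the blocks of size $N$. Let $J_r^1$ be its kernel. The double cosets of positive elements of the Levi subgroups $\GL_N\times\GL_2$ above $Q_r$ generate a finitely generated commutative Hecke algebra. Let $\n$ be its maximal ideal of residue characteristic $p$ at which $\Delta_r$ is trivial and the Satake parameters, multiplied by $q_v^{1/2}$, are $(-1,\dots,-1)$ on $\GL_N$ and $(1,1)$ on $\GL_2$.

\begin{prop}\label{prop:theta}
After scaling $\Theta$, and possibly composing $\iota$ with complex conjugation, the following hold.
\begin{enumerate}
\item The Fourier coefficients of $\Theta_r$ at all cusps lie in $\O[\Delta_r]$.
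\item At split places outside $\Sigma\cup Q_r$, $\Theta_r$ is a Hecke eigenform with the eigenvalues of $1\oplus\eps\oplus T_\xi\otimes\Z_p[\Delta_r](\pm a_r)$. Modulo $\nu_r$ it is an eigenform above $Q_r$, with eigenvalues belonging to $\n$.
\item The trace of $\Theta_r\bmod u$ to level $J$ lies in $\Z_p^\times\Theta$.
\item For each $j$ and almost all $r$, the Fourier coefficients of $\Theta_r$ at singular matrices, at all cusps, lie in $(p^j,u^d)$.
\end{enumerate}
\end{prop}

The change of $\iota$ does not change $V$, since the Hecke field of $\pi$ is totally real.

\begin{proof}
(1) The cusps are represented by elements $g\in G(\A_{F,f}^p)$. Up to a constant and a $p$-adic unit, the coefficient at $g$ and at the Hermitian matrix $\beta$ is
\begin{equation}\label{eq:fourier}
\sum_h\frac{[\det h]}{|\Gamma_h|}\sum_{x\in\mathbf V^{n+1},\ (x,x)=\beta}P(x,\phi(h))\,(\omega(g)\Phi_r)(h^{-1}x).
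\end{equation}
Here $P$ is the fixed harmonic polynomial of \cite{KV}, $h$ runs over representatives of a class set of $H$, and $\Gamma_h$ is the finite stabilizer. By our choice of sign, this class set does not depend on $r$. We take $h_p=1$, so that only $p$-integral $x$ occur. Away from $p$, the Weil representation and the partial Fourier transforms between its models preserve $\O$-valued functions. So the denominators are bounded, and we remove them by scaling. The same argument applies to the complex conjugates of the coefficients, and to $\theta_n$.

(2) It is enough to check this after applying a character $\psi$. The first assertion is the unramified theta correspondence. Above $Q_r$, the function $\Phi_r$ is supported on matrices of rank $N$, and the lift afforded by this orbit is $(\sigma_v\otimes\psi_v)^\vee\times\1_{\GL_2}$. If $\psi$ is ramified, the only constituent of its Jacquet module with the right transformation law is $(\sigma_v\otimes\psi_v)^\vee\otimes\1_{\GL_2}$. This belongs to $\n$ because the primes of $Q_r$ are admissible.

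(3) Let $v$ lie above $Q_r$. A plane in $\F_{q_v}^{N+2}$ has $q_v^{2N}$ complements. So the trace of $\Phi_{r,v}\bmod u$ is $q_v^{2N}$ times the characteristic function of the integral matrices of rank $N$ modulo $v$. By the Godement--Jacquet identity, the trace of $\Theta_r\bmod u$ is $\prod_vq_v^{2N}L(3/2,\sigma_v)^{-1}\cdot\Theta$. Each factor lies in $\Z_p$ and is congruent to $2^N$ modulo $p$.

(4) Let $\Phi'$ be a Schwartz function on $\mathbf V^n$ above $\Sigma$, standard at $p$. Let $\vartheta_r(\Phi')$ be the holomorphic lift of $\phi\otimes[\det]$ to $\U(n,n)$ formed with $\Phi'$, with $\Phi_v^0$ above $Q_r$, and with standard data elsewhere. If $\psi$ is ramified, then $\theta_n(\sigma\otimes\psi)$ is cuspidal. It is zero or a twist by $\psi^{\pm1}$ of the fixed representation $\sigma'=\bigotimes\theta_n(\sigma_v)$. This $\sigma'$ has multiplicity at most one in the discrete spectrum (\cite[Th\'eor\`eme 5.9]{Lab}; see also \cite{Mok}). Since $\psi$ is trivial above $\Sigma$, the uniqueness of the local theta maps gives
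\begin{equation}\label{eq:c}
\psi(\vartheta_r(\Phi'))=c(\psi)\cdot f_{\Phi'}\otimes\psi^{\pm1}(\det).
\end{equation}
Here $f_{\Phi'}\in\sigma'$ is independent of $r$ and $\psi$, and the scalar $c(\psi)$ is independent of $\Phi'$. If $\sigma'$ is not automorphic we put $c(\psi)=0$. Comparing one nonzero Fourier coefficient in \eqref{eq:c} shows that $c(\psi)=\psi(c_r)$ for a bounded sequence $(c_r)$. The sequence $(\bar c_r)$ obtained by conjugating coefficients is also bounded.

We apply the Rallis inner product formula \cite{GQT,Ya} to \eqref{eq:c}. The local integrals at $\Sigma$ and at infinity do not depend on $\psi$. At a split unramified place the integral is $L(1/2,\Pi_v\otimes\psi_v)\prod_{i=1}^N(1-q_v^{-i})$. Above $Q_r$ it is $\langle\Phi_v^0,\Phi_v^0\rangle=\prod_{i=1}^N(1-q_v^{-i})$. This is given by the same formula, since the $L$-factor there is $1$. Hence $|c(\psi)|^2=C\,L(1/2,\Pi\otimes\psi)$ with $C$ independent of $r$ and $\psi$. By Proposition \ref{prop:L},
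\[
c_\infty(u)\,\bar c_\infty((1+u)^{-1}-1)=C\prod_{\mu\in\Gal(F/\Q)^\wedge}\cL_{\xi\mu,\infty}(u).
\]
If $\chi$ is one of the $d$ characters of $\Gal(F_1/\Q)$ with $L(1/2,\pi\otimes\xi\chi)=0$, then $L(1/2,\pi\otimes\xi^{-1}\chi^{-1})=0$ as well. So the factors with $\mu=\chi$ and $\mu=\xi^{-2}\chi^{-1}$ are divisible by $u$. These are $2d$ different factors. Hence $u^d$ divides $c_\infty$ or $\bar c_\infty$. Changing $\iota$ if necessary, we may assume that $u^d\mid c_\infty$.

It remains to show that the singular coefficients lie in $p^{-C}(c_r,\nu_r)$. Changing $g$, we may assume that the last row and column of $\beta$ vanish. Then $x_{n+1}=0$ in \eqref{eq:fourier}, because $\mathbf V$ is anisotropic. So the coefficient is one of the lift to $\U(n,n)$ formed with the restriction of $\omega(g)\Phi_r$ to $\mathbf V^n$. The parabolic subgroup with Levi factor $\GL_1\times\U(n,n)$ acts on this restriction through $\U(n,n)$ and $p$-adic units. By the Iwasawa decomposition we may thus assume that $g$ lies in a fixed maximal compact subgroup. The restriction is then standard outside $\Sigma\cup Q_r$, and above $\Sigma$ it lies in a fixed finite set.

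Above $Q_r$ it is an $\O[\Delta_r]$-valued function on $M_N(F_v)$ with the same transformation law as $\Phi_v^0$ under left translation by $\GL_N(\O_v)$. The stabilizer of a singular matrix contains elements of every unit determinant. So modulo $\nu_r$ this function is supported on invertible matrices, and is a finite $\O[\Delta_r]$-linear combination of right translates of $\Phi_v^0$. Our coefficient is therefore, modulo $\nu_r$, an integral combination of coefficients of prime-to-$p$ translates of finitely many $\vartheta_r(\Phi')$. The translates of the $f_{\Phi'}$ have bounded denominators by the $q$-expansion principle. Now \eqref{eq:c} gives the claim.
\end{proof}

\section{A patched family of cusp forms}\label{sec:family}

The parameter \eqref{eq:HC} is not that of a holomorphic discrete series, and it is singular when $w_n=0$. In this section we put the limit of the $\Theta_r$ into a family whose other classical members have large weight.

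\subsection{Classical forms}
Let $X$, $X_r^0$ and $X_r^1$ be smooth toroidal compactifications over $\Z_p$ of the unitary Shimura varieties of levels $J$, $J_r^0$ and $J_r^1$ \cite{Lan1}. We use levels for the similitude group with full similitude factor. We always add principal level $q_4$, which makes the level neat, and then take invariants. The group involved has order prime to $p$, because $q_4$ is a primitive root and $p-1>N+2$. Unipotent elements map trivially to $\Delta_r$, so $X_r^1\to X_r^0$ is an \'etale $\Delta_r$-cover for a common cone decomposition. For large $r$ it defines a local system $\underline{A/p^j}$ on $X_r^0$.

Let $\Ha$ be a lift of a power of the Hasse invariant to the minimal compactification of $X$. It is a section of $\omega^k$, where $\omega$ is the determinant of the Hodge bundle and $p-1\mid k$. Let $\cE_0$ be the subcanonical extension of the automorphic bundle of $\Theta$, and put $\cE_z=\cE_0\otimes\omega^{kz}$. The higher direct images of $\cE_z$ on the minimal compactification vanish \cite{Lan3}. In particular $H^1(X,\cE_z/p)=0$ for large $z$. By Proposition \ref{prop:theta} and the $q$-expansion principle \cite{Lan1,Lan2},
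\begin{equation}\label{eq:cusp}
\Theta_r\in H^0(X_r^0,\cE_0\otimes\underline{A/p^j})_\n\otimes\O\qquad\text{for almost all }r .
\end{equation}

Let $z$ be large. By \cite[Theorem 2.3.3]{ACC}, an eigenform $f$ of weight $\cE_z$ has a semisimple representation $\rho_f$ of $G_K$ of dimension $N+2$. It is unramified above the primes at which $K$ and the level are unramified. It satisfies local--global compatibility, including monodromy, above every prime which splits in an imaginary quadratic subfield of $K$, and so above $\Sigma\cup Q_r$. At each $\p\mid p$ it is de Rham. By \eqref{eq:HC}, the Hodge--Tate weights of $\rho_f\otimes\eps^{-kz}$ at $\p$ are
\begin{equation}\label{eq:weights}
\{-x_1-\tfrac12,\dots,-x_n-\tfrac12,\,0\}\ \cup\ \bigl(2kz+\{-1,\,x_n-\tfrac12,\dots,x_1-\tfrac12\}\bigr).
\end{equation}
We call the first $n+1$ of these \emph{small}. They are the negative weights of $V$, together with $0$.

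\subsection{Overconvergent forms}\label{sec:oc}
Replace $\Ha$ by its $p^c$-th power for a large $c$. Let $\fX$ be the formal scheme over $X$ given by $Y\cdot\Ha=p$, and define $\fX_r^0$ and $\fX_r^1$ by pullback. These are regular, so the integral sections of $\cE_0$ are those of supremum norm at most $1$. The corresponding formal schemes over the minimal compactifications are affine, so $\cE_0/p$ has no higher cohomology. By d\'evissage, $H^0(\fX_r^0,\cE_0\otimes-)$ is exact on local systems coming from finite $\Z_p[\Delta_r]$-modules. The grading by powers of $Y$ shows that the sections of $\cE_0/p$ form a direct sum of finite modules for the Hecke operators away from $p$.

We recall the standard theory of the Hecke action; see \cite{AIP,Bra}. At Siegel parahoric level, the positive Hecke operators at $p$ include the operator $U_p$. Inverting $U_p$ gives the spherical Hecke algebra of the Levi subgroup $\prod_{\p\mid p}\GL_{n+1}(K_\p)$. We fix finitely many generators, each multiplied by a large power of $U_p$. They act on $H^0(\fX,\cE_0)[1/p]$, and $U_p$ is compact. For a classical eigenform $f$ of weight $\cE_z$ and finite slope, the parameters of the factor at $\p$ select $n+1$ of the eigenvalues of $\varphi$ on $D_{\mathrm{st}}(\rho_f\otimes\eps^{-kz}|_{G_\p})$. With the usual integral normalization, these are the roots of a polynomial $Q_\p$ whose coefficients are Hecke operators independent of $z$.

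Following Coleman \cite{Co}, we identify weights $\cE_z$ and $\cE_0$ by dividing by $\Ha^z$. This multiplies each Hecke correspondence by $\mathsf j^z$, where $\mathsf j$ is the normalized ratio of the two pullbacks of $\Ha$. For $c$ large we have $\mathsf j\equiv1\bmod p^2$. So the operators in weight $\cE_z$ are the values at $w=z$ of power series in $pw$. The coefficients of these series have norm at most $1$ away from $p$, and bounded norm at $p$. All of this also holds on $\fX_r^1$, with the same $c$ and the same bounds. Indeed, the estimates are pointwise, and the correspondences at $p$ are pulled back from level $J$.

\begin{lem}\label{lem:classical}
Fix a bound for the slope of $U_p$, and let $z$ be large. The overconvergent cusp forms of weight $\cE_z$, level $J$ and bounded slope are classical. They are generated over the Hecke algebra at $p$ by the projections of elements of $H^0(X,\cE_z)$. For an eigenform among them, the roots of $Q_\p$ have valuation $O(1)$, and the other eigenvalues of $\varphi$ have valuation $2kz+O(1)$.
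\end{lem}

\begin{proof}
The first statement is the classicality theorem for small slopes \cite{BPS,BP}. By \eqref{eq:weights} and weak admissibility, all slopes of $\varphi$ lie in $[-C,2kz+C]$, and at each $\p$ their sum is $2kz(n+1)+O(1)$. The sum of the selected slopes over all $\p$ is bounded, so the last statement follows. The two blocks of parameters are therefore unlinked. So the local component at $p$ is irreducibly induced from a spherical representation of the Levi subgroup, and is spherical. By the Iwasawa decomposition, the spherical vector generates its Jacquet module.
\end{proof}

We now choose eigenvalues at $p$ for $\Theta$. By Lemma \ref{lem:p}(2), there is a $\varphi$-stable complement $D_\p^+$ to $\mathrm{Fil}^0$ in $D_\cris(V_\xi|_{G_\p})\otimes L$, for some finite extension $L/\Q_p$. Choose one at one place of each pair $\{\p,\mathsf c\p\}$, and take its annihilator at the other. Put
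\begin{equation}\label{eq:Q0}
Q_{\p,0}(x)=(x-1)\det(x-\varphi\mid D_\p^+).
\end{equation}
This system of eigenvalues occurs in the Jacquet module of $\sigma_v^\vee\times\1_{\GL_2}$. Indeed, $\sigma_v$ is an irreducible principal series, so any $n$ of its parameters can be selected. On $\1_{\GL_2}$ the positive operator acts by its degree, so of the two eigenvalues $1$ and $p^{-1}$ it selects the one of larger valuation. Since the spherical vector generates the Jacquet module, $\Theta$ has a nonzero projection to the generalized eigenspace \eqref{eq:Q0}.

The next lemma is the usual property of Taylor--Wiles primes; compare \cite[\S5]{KT}.

\begin{lem}\label{lem:TW}
The trace maps $H^i(X_r^0,\cE_z/p^j)_\n$ isomorphically onto the direct summand of $H^i(X,\cE_z/p^j)$ on which the parameters above $Q_r$ reduce to $\{-1,\dots,-1,1,1\}$. The same holds for $H^0(\fX_r^0,\cE_0/p^j)$.
\end{lem}

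\begin{proof}
We may assume $j=1$ and treat one place $v$ at a time. Since $q_v\equiv1\bmod p$ and $p>N+2$, the Iwahori subgroup has index prime to $p$ in $\GL_{N+2}(\O_v)$, and its Hecke algebra is $\F_p[\Z^{N+2}\rtimes S_{N+2}]$. Our two cohomology groups are obtained from the one at Iwahori level by taking invariants under $S_N\times S_2$ and under $S_{N+2}$. At Iwahori level, the part with the given unordered parameters is induced from the generalized eigenspace of $\Z^{N+2}$ for the ordered tuple $(-1,\dots,-1,1,1)$. This tuple has stabilizer $S_N\times S_2$, so the lemma follows from Frobenius reciprocity.
\end{proof}

\subsection{Patching}
Consider the field cut out over $K$ by $\overline T_\xi\oplus\mu_p$, and its maximal pro-$p$ extension unramified outside $S_0\cup\{q_0\}\cup Q_r$. Let $G_r$ be the Galois group of this extension over $K$. The number of generators of $G_r$ is bounded, so there are surjections $\mathcal G\to G_r$ from one finitely generated free profinite group. Let $G_\infty$ be the inverse limit of those finite quotients of $\mathcal G$ which are quotients of $G_r$ for almost all $r$.

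Every sequence $g_r\in G_r$ has a limit in $G_\infty$, and by Chebotarev every element of $G_\infty$ is a limit of Frobenius elements at split places outside $\Sigma\cup Q_r$. Taking limits also gives representations $T_\xi$ and $\eps$ of $G_\infty$, and a character $a_\infty:G_\infty\to\Z_p$ coming from the $\pm a_r$ of Proposition \ref{prop:theta}(2). Local Galois groups are finitely generated, so the decomposition groups above $\Sigma$ map continuously to $G_\infty$. After numbering the places above $Q_r$, we also have limits of the inertia groups at these places.

Let $\m$ be the maximal ideal of the Hecke algebra away from $\Sigma$ given by $\Theta_r$. Let $\T_{z,r}$ be the algebra generated on $H^0(X_r^1,\cE_z)_\m$ by $\Delta_r$ and the operators at split places outside $\Sigma\cup Q_r$. It is reduced, and for large $z$ the traces of the $\rho_f$ give a pseudocharacter $D_{z,r}:G_r\to\T_{z,r}$.

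\begin{prop}\label{prop:family}
There are a closed disc $\fD$ over $L$ about $w=0$, a finite free $\O(\fD)$-algebra $\T$ with one point above $0$, and a continuous pseudocharacter $D:G_\infty\to\T$ of dimension $N+2$, with the following properties.
\begin{enumerate}
\item There is a surjection $\varrho:\T/w\T\to A_L=A\otimes L$ with $\varrho\circ D=1+\eps+\tr(V_\xi\otimes A_L(a_\infty))$.
\item For large integers $z\in\fD$, the specialization of $D$ at $z$ is the image of a pseudocharacter $D^z$ with values in a finite flat $\Z_p$-algebra $\T^z$. For each $j$ and almost all $r$, the pair $(\T^z/p^j,D^z)$ is a quotient of $(\T_{z,r},D_{z,r})$.
\item Every point of $\T$ above such a $z$ comes from an eigenform $f$ as in Lemma \ref{lem:classical}. There are monic polynomials $Q_\p^\sharp\in\O(\fD)[x]$ which specialize at $0$ to powers of $Q_{\p,0}$, and at $z$ to multiples of the polynomials $Q_\p$ of these $f$.
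\end{enumerate}
\end{prop}

\begin{proof}
Put
\[
\mathfrak B=\varprojlim_j\prod\nolimits_{\mathfrak F}H^0(\fX_r^0,\cE_0\otimes\underline{A/p^j}).
\]
By the exactness noted in Section \ref{sec:oc}, this is a $p$-adically complete flat $A$-module. By the uniform bounds there, $\mathfrak B\langle w\rangle[1/p]$ carries the weight $w$ action of the operators at $p$, and of every sequence of integral operators away from $\Sigma$. Modulo $p$ the latter do not depend on $w$. So the projectors for $\n$ give an idempotent on $\mathfrak B\langle w\rangle$. Let $\mathfrak M$ be its image.

By Lemma \ref{lem:TW}, the trace identifies $\mathfrak M/u\mathfrak M$ with a direct summand of the module obtained in the same way from the constant sequence $H^0(\fX,\cE_0)$. A compact operator has finitely generated image modulo each $p^j$, so its ultrapower is again compact, with the same finite slope subspaces. Hence $U_p$ is compact on each of the $d$ graded pieces $u^i\mathfrak M/u^{i+1}\mathfrak M$. It follows that $U_p^d$ is compact on $\mathfrak M[1/p]$.

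By Riesz theory \cite{Co,Bu}, over a small disc $\fD$ there is a Hecke-stable direct summand $\cN$ of finite rank whose fiber at $0$ is the generalized eigenspace \eqref{eq:Q0}. Choose a $\Z_p$-linear form $\O\to\Z_p$ such that the image of $\Theta$ still has nonzero projection to that eigenspace. Apply it to \eqref{eq:cusp}, pass to the limit, and project to $\cN/w\cN$. By Proposition \ref{prop:theta}(2), we obtain an eigenvector $\Theta_\infty$ for all sequences of operators outside $\Sigma\cup Q_r$, with eigenvalues in $A$. By Proposition \ref{prop:theta}(3) it is nonzero modulo $u$. Since $\cN/w\cN$ is free over $A_L$, the module $A_L\Theta_\infty$ is free of rank one.

Shrink $\fD$ and replace $\cN$ by the summand whose fiber at $0$ is the generalized eigenspace of $\Theta_\infty$ for all of these operators. Let $\T\subset\End(\cN)$ be generated over $\O(\fD)$ by $u$ and the sequences of operators outside $\Sigma\cup Q_r$. Its action on $\Theta_\infty$ defines $\varrho$. These operators are power-bounded, so after shrinking $\fD$ once more their eigenvalues on $\cN$ all reduce to those given by $\m$.

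The fiber of $\cN/u\cN$ at $z$ is a summand of a space of forms of level $J$ and bounded slope. So Lemma \ref{lem:classical} gives (3), with $Q_\p^\sharp=\det(Q_\p(x)\mid\cN)$.

For large $z$, put
\[
M_z=\varprojlim_j\prod\nolimits_{\mathfrak F}H^0(X_r^0,\cE_z\otimes\underline{A/p^j})_\m .
\]
Lemma \ref{lem:TW} gives $H^1(X_r^0,\cE_z/p)_\n=0$ for all $r$. So the $r$-th term is a quotient of $H^0(X_r^1,\cE_z)_\m$, and $M_z$ is a finite free $A$-module with $M_z/uM_z=H^0(X,\cE_z)_\m$. Division by $\Ha^z$ and projection give a map from $M_z$ to the fiber $\cN_z$. Its image generates $\cN_z$ over the Hecke algebra at $p$. This holds modulo $u$ by Lemma \ref{lem:classical}, and $u$ is nilpotent. Thus the operators away from $p$ act on $\cN_z$ through the algebra $\T^z$ which they generate on $M_z$. The limit of the $D_{z,r}$ is a continuous pseudocharacter $D^z:G_\infty\to\T^z$ with the property in (2).

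If $g\in G_\infty$ is the limit of Frobenius elements at places $v_r$, let $D(g)\in\T$ be the sequence of Hecke operators giving the traces at the $v_r$. It acts on $\cN_z$ by $D^z(g)$. The points $z$ are Zariski dense, so $D$ is a well-defined pseudocharacter. Its values are bounded, and hence relatively compact after shrinking $\fD$. Its continuity then follows from that of the $D^z$. Finally, the fiber of $\T$ at $z$ acts faithfully on $\cN_z$ for all but finitely many $z$. This gives (2).
\end{proof}

\section{Galois cohomology classes}\label{sec:galois}

Let $H^1_f(G_\infty,V_\xi\otimes A_L(a_\infty))$ be the space of classes whose restriction to each decomposition group above $p$ lies in $H^1_f$. The goal of this section is the following.

\begin{prop}\label{prop:lower}
We have $\dim_LH^1_f(G_\infty,V_\xi\otimes A_L(a_\infty))\geq d$.
\end{prop}

Let $\Lambda$ be the ring of germs of analytic functions at $w=0$, a henselian discrete valuation ring. We now write $\T$ for $\T\otimes_{\O(\fD)}\Lambda$, and shrink $\fD$ whenever necessary. Put $R=\T[G_\infty]/\ker D$. This is a finite $\T$-module because $G_\infty$ is finitely generated \cite{WE}. It embeds in some $\T^e$ by a map $x\mapsto(D(xg_i))_i$, so it is free over $\Lambda$.

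At the closed point, $D$ is the sum of the traces of the three distinct absolutely irreducible representations $1$, $V_\xi$ and $\eps$. By \cite[Theorem 1.4.4]{BC}, $R$ is a generalized matrix algebra with blocks of sizes $1,N,1$. Denote its off-diagonal $\T$-modules by $R_{ij}$, with $i,j\in\{1,V,\eps\}$. The pairings $R_{ij}\times R_{ji}\to\T$ are nondegenerate. Let
\[
\cP=Re_1=\T\oplus R_{V1}^N\oplus R_{\eps1}
\]
be the column belonging to the trivial character.

\subsection{Places above $p$}
Fix $\p\mid p$. For a representation $M$ of $G_\p$, let $D^+(M)$ be the part of $D_\cris(M)$ killed by a power of $Q_{\p,0}(\varphi)$. This is a left exact functor. By purity, $D^+(1)$, $D^+(V_\xi)$ and $D^+(\eps)$ have dimensions $1$, $n$ and $0$. Write $t_H$ for the sum of the jumps of a filtration. Then $t_H(D^+(1))=0$. By the choice of $D_\p^+$, the number $t_V=t_H(D^+(V_\xi))$ is the sum of the negative weights of $V$.

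\begin{lem}\label{lem:periods}
\begin{enumerate}
\item On $G_\infty$-subquotients of $\cP/w\cP$, the functor $D^+$ is exact and $t_H\circ D^+$ is additive.
\item On no irreducible component of $\T$ does $D$ have a one-dimensional constituent specializing to $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth curve with a finite map to $\fD$, and a point $o$ above $0$, such that near $o$ the restriction of $D$ to each component of $\T$ becomes a sum of traces of generically absolutely irreducible families. Let $\cM$ be one of these families, or the pullback of $\cP$. Twist it by $\eps^{-kw}$, which does not change its fiber at $o$. Below, $z$ runs over a sequence of points above large integers tending to $o$.

We first check that $\cM_z$ is crystalline for almost all $z$. In the first case it is a constituent of some $\rho_f\otimes\eps^{-kz}$. In the second, $R_z\to\T_z^e$ is injective for almost all $z$. So $R_z$ is a quotient of a sum of copies of the span of the translates of the function $D^z$. By Proposition \ref{prop:family}(2), a lattice in this span is, modulo any $p^j$, a subquotient of a sum of representations $\rho_f$ of weight $\cE_z$ and level prime to $p$. These are crystalline with fixed weights. By Berger's theorem \cite{Be} such a limit is crystalline.

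Let $\delta(\cM)$ be the number of small weights of $\cM_z$ and $\tau(\cM)$ their sum. Passing to a subsequence, we may assume that they do not depend on $z$. By Lemma \ref{lem:classical}, $D_\cris(\cM_z)$ is the direct sum of a part $D_z^+$ with bounded slopes and a part with slopes $2kz+O(1)$. The first part is the one killed by a power of $Q_\p^\sharp(\varphi)$. For large $z$, weak admissibility shows that $D_z^+$ has no large weight. Comparing the sum of all slopes with the sum of all weights then gives
\[
\dim D_z^+=\delta(\cM),\qquad t_H(D_z^+)=\tau(\cM).
\]

We claim that $D^+(\cM_o)$ has a $\varphi$-stable subspace of dimension $\delta(\cM)$ with $t_H\geq\tau(\cM)$. After a fixed Tate twist we may assume that all weights are nonnegative. Then $D_\cris(\cM_z)$ is the space of $\Gamma$-invariants in the $(\varphi,\Gamma)$-module of $\cM_z$ over the Robba ring. Let $\mathcal D$ be the $(\varphi,\Gamma)$-module of the family, and let $Q$ be a large power of $Q_\p^\sharp$. The module $\mathcal D^{\Gamma=1,Q(\varphi)=0}$ is $H^0$ of a $(\varphi,\Gamma)$-module. The cohomology of such a module is given by a perfect complex which commutes with base change \cite[\S4.4]{KPX}. So this module is free of rank $\delta(\cM)$ near $o$, it specializes to $D_z^+$ for almost all $z$, and its fiber at $o$ injects into $D^+(\cM_o)$. At each $z$, the wedge product of a basis is divisible by $t^{\tau(\cM)}$, where $t$ is Fontaine's element. The quotient of $\bigwedge^{\delta(\cM)}\mathcal D$ by a power of $t$ is, at a fixed radius, a product of finite projective modules over the curve. So the divisibility holds in the family, and hence at $o$. This proves the claim.

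Let $m_1$ and $m_V$ be the multiplicities of $1$ and $V_\xi$ in $\cM_o$. Left exactness gives $\dim D^+(\cM_o)\le m_1+nm_V$. If equality holds, then $D^+$ is exact on subquotients of $\cM_o$. It induces the filtration on subobjects and respects it on quotients, so $t_H\circ D^+$ is then subadditive. By the claim,
\begin{equation}\label{eq:ineq}
\delta(\cM)\le m_1+nm_V,\qquad\text{and if equality holds then}\quad\tau(\cM)\le t_H(D^+(\cM_o))\le m_Vt_V .
\end{equation}
Sum over the irreducible families on one component of $\T$. By \eqref{eq:weights}, the $\delta(\cM)$ add up to $n+1$ and the $\tau(\cM)$ add up to $t_V$. So equality holds throughout \eqref{eq:ineq} for each of them. The trace of $\cP$ is a sum of their traces, so equality also holds for $\cP$. This proves (1).

For a constituent as in (2), we get $\delta=1$ and $\tau=0$ at every $\p\mid p$. Then $\rho_f$ contains $\eps^{kz}$ times a character of finite order, for arbitrarily large $z$. This is impossible, since the Satake parameters of unitary representations at a fixed place are bounded.
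\end{proof}

\subsection{Extensions of $1$ by $\eps$}

\begin{lem}\label{lem:units}
We have $R_{\eps1}=R_{\eps V}R_{V1}$.
\end{lem}

\begin{proof}
Suppose not. By \cite[Theorems 1.5.5 and 1.5.6]{BC}, a nonzero $\T$-linear map $R_{\eps1}/R_{\eps V}R_{V1}\to L$ gives a nonsplit extension
\[
0\longrightarrow\eps\longrightarrow M\longrightarrow1\longrightarrow0
\]
which is a quotient of $\cP/w\cP$. We study it locally.

Let $\p\mid p$. By Lemma \ref{lem:periods}(1), $D^+(M)$ maps isomorphically to $D^+(1)$, and $t_H(D^+(M))=0$. So $D^+(M)\subset\mathrm{Fil}^0D_\cris(M)^{\varphi=1}=M^{G_\p}$, and the extension splits at $\p$.

Let $v$ lie above $Q_r$, and let $f$ be an eigenform contributing to $\T_{z,r}$. By the definition of $\n$, the two blocks of parameters at $v$ are unlinked. So $\rho_f|_{G_v}$ is the direct sum of a representation of dimension $N$ with residual Frobenius eigenvalues $-1$, and an unramified one of dimension $2$ with residual eigenvalues $1$. Let $g_v\in G_r$ be the prime-to-$p$ part of a Frobenius element. It acts on these summands by $-1$ and $1$. Hence $\rho_f((\gamma-1)(1+g_v))=0$ for $\gamma$ in inertia. By Proposition \ref{prop:family}(2) and the density of the points $z$, the limit of these elements lies in $\ker D$. The limit of the $g_v$ acts trivially on $M$, since it has order prime to $p$ and $\eps(g_v)=1$. So inertia acts trivially on $M$.

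Now let $v\nmid p$ lie above $S_0\cup\{q_0\}$. Write $I_v/I'_v\cong\Z_p$, with $I_v'$ of pro-order prime to $p$, and let $\gamma\in I_v$ lift a generator. The image of $I'_v$ in $G_r$ is a fixed finite group. Let $e'$ be its averaging idempotent, and put $x=(\gamma-1)e'$. Let $\kappa$ be the rank of $x$ on $V_\xi$. The Swan conductor of $\rho_f$ and the rank of $\rho_f(e')$ depend only on the residual representation. So \eqref{eq:conductor} implies that $\rho_f(x)$ has rank at most $\kappa$. Hence $\tr\bigwedge^{\kappa+1}\rho_f(xy)=0$ for all $y$ in the group algebra. After polarization this is a polynomial identity among traces of group elements. It therefore holds for $D$, for all $y\in R$.

Embed $R$ in a matrix algebra over a commutative ring \cite[\S1.3]{BC}. Choose an invertible minor of size $\kappa$ in the $V$-block of $x$. Add the row $\eps$ and the column $1$ to obtain a minor $\mu\in R_{\eps1}$. Expanding it gives
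\[
\mu\in\T^\times x_{\eps1}+R_{\eps V}R_{V1}.
\]
Take $y$ to be the sum of the $\kappa$ matrix units which pair the chosen rows and columns, and of an arbitrary element of $R_{1\eps}$. The identity gives $\mu R_{1\eps}=0$, so $\mu=0$. Thus $x_{\eps1}\in R_{\eps V}R_{V1}$, and $M$ is unramified at $v$.

We obtain a nontorsion class in $H^1(G_\infty,\Z_p(1))$ which is trivial above $p$ and on all the other inertia groups. For each $j$ and almost all $r$, its reduction modulo $p^j$ comes from a class on $G_r$ with the same properties. This class lies in the finite group $H^1(\O_K[1/p],\mu_{p^j})$, so it is the same for almost all $r$. In the limit over $j$ we get a nonzero element of the torsion-free group $\O_K[1/p]^\times\otimes\Z_p$ which is trivial at every place above $p$. This contradicts Leopoldt's conjecture, which holds for the abelian field $K$ by Brumer's theorem \cite{Bru}.
\end{proof}

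\begin{proof}[Proof of Proposition \ref{prop:lower}]
Modulo the ideal $R_{1V}R_{V1}+R_{1\eps}R_{\eps1}$, the pseudocharacter $D$ has a summand which is a character lifting $1$. By Lemma \ref{lem:periods}(2), this ideal lies in no minimal prime of $\T$, so it contains a power of $w$. By Lemma \ref{lem:units} it equals $R_{1V}R_{V1}$. Since $\T$ is free over $\Lambda$, it follows that $R_{V1}$ is a faithful $\T$-module. Its Fitting ideal is therefore zero, and so is that of the $A_L$-module $R_{V1}\otimes_{\T,\varrho}A_L$. Thus
\[
\dim_L\Hom_\T(R_{V1},A_L)=\dim_L(R_{V1}\otimes_\T A_L)\geq d .
\]

By Proposition \ref{prop:family}(1) and \cite[Proposition 1.5.1]{BC}, $\varrho$ kills $R_{ij}R_{ji}$ for $i\neq j$. By Lemma \ref{lem:units},
\[
R_{V\eps}R_{\eps1}=R_{V\eps}R_{\eps V}R_{V1}\subset(\ker\varrho)R_{V1}.
\]
So \cite[Theorem 1.5.5]{BC} gives an injection of $\Hom_\T(R_{V1},A_L)$ into $H^1(G_\infty,V_\xi\otimes A_L(a_\infty))$. Let
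\[
0\longrightarrow V_\xi\otimes A_L(a_\infty)\longrightarrow M\longrightarrow A_L\longrightarrow0
\]
be an extension in its image. It is an $R/wR$-module and $\cP$ is projective, so the surjection $\cP/w\cP\to A_L$ factors through $M$. By Lemma \ref{lem:periods}(1), $D_\cris(M)\to D_\cris(A_L)$ is surjective at each $\p\mid p$. This says that the class of $M$ lies in $H^1_f$.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Take $p$ and $\xi$ as in Section \ref{sec:notation}, and $\ell$ as in Proposition \ref{prop:primes}(1). We show that $d\le\lambda_0\lambda_1$ for each $\pi=\pi_i$. Since $\lambda_0$ and $\lambda_1$ do not depend on $m$ or $\ell$, the theorem follows with $\lambda=t\lambda_0\lambda_1$.

We may assume $d\geq1$. Let $\mathcal H\subset H^1(G_\infty,T_\xi\otimes A(a_\infty))$ be the subgroup of classes which lie in $H^1_f$ above $p$. It is a saturated submodule of a finite free $\Z_p$-module, and its rank is at least $d$ by Proposition \ref{prop:lower}. So $\mathcal H/p^j$ injects into $H^1(G_\infty,T_\xi\otimes(A/p^j)(a_\infty))$. For almost all $r$, these finitely many classes come from distinct classes on $G_r$. They satisfy the local conditions of Section \ref{sec:selmer} above $S$, because they are reductions of integral classes and $a_r$ is trivial there. They are unramified outside $S\cup Q_r$, and the local cohomology above $Q_r$ vanishes. Hence
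\[
\mathcal H/p^j\hookrightarrow\Sel\bigl(K,T_\xi\otimes(A/p^j)(\pm a_r)\bigr).
\]
Corollary \ref{cor:length} gives $dj\le\lambda_0\lambda_1j+C$ for all $j$, so $d\le\lambda_0\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $m$ with $p^m>\lambda+1$. For each $\ell$ in a set of positive density, Theorem \ref{thm:family} gives a nontrivial character $\chi$ modulo $\ell$ with $\prod_iL(1/2,\pi_i\otimes\xi\chi)\ne0$. The character $\xi\chi$ is even and has conductor $q_0\ell$. It is trivial on $S_0$, by the choice of $\xi$ and because $S$ splits in $F_1$. The Chebotarev density theorem gives the count.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), apply Theorem \ref{thm:main} to $\pi$ and $\pi\otimes\eta$.

In case (2), inertia at each prime $q\neq p$ acts unipotently on $V$, so it lies in the identity component of the monodromy group. By a theorem of Serre, the field cut out by the component group is independent of $p$. It is thus unramified at every prime, and equals $\Q$. So the monodromy group is connected, and (D) holds as in the proof of Lemma \ref{lem:p}.

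In case (3), $\Sym^{2n-1}f$ is a regular algebraic cuspidal representation by Newton and Thorne \cite{NT}. It is of symplectic type, and it satisfies (D) by the Sato--Tate theorem.
\end{proof}

\begin{thebibliography}{BLGGT}

\bibitem[ACC]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).

\bibitem[AIP]{AIP} F.~Andreatta, A.~Iovita and V.~Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. \textbf{181} (2015).

\bibitem[AG]{AG} A.~Ash and D.~Ginzburg, \emph{$p$-adic $L$-functions for $\GL(2n)$}, Invent. Math. \textbf{116} (1994).

\bibitem[AKY]{AKY} H.~Atobe, S.~Kondo and S.~Yasuda, \emph{Local newforms for the general linear groups over a non-archimedean local field}, Forum Math. Pi \textbf{10} (2022).

\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

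\bibitem[BR]{BR} L.~Barthel and D.~Ramakrishnan, \emph{A nonvanishing result for twists of $L$-functions of $\GL(n)$}, Duke Math. J. \textbf{74} (1994).

\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

\bibitem[Be]{Be} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004).

\bibitem[BPS]{BPS} S.~Bijakowski, V.~Pilloni and B.~Stroh, \emph{Classicit\'e de formes modulaires surconvergentes}, Ann. of Math. \textbf{183} (2016).

\bibitem[BP]{BP} G.~Boxer and V.~Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[Bra]{Bra} R.~Brasca, \emph{Eigenvarieties for cuspforms over PEL type Shimura varieties with dense ordinary locus}, Canad. J. Math. \textbf{68} (2016).

\bibitem[Bru]{Bru} A.~Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967).

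\bibitem[Bu]{Bu} K.~Buzzard, \emph{Eigenvarieties}, in $L$-functions and Galois representations, Cambridge Univ. Press, 2007.

\bibitem[Co]{Co} R.~Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. \textbf{127} (1997).

\bibitem[DJR]{DJR} M.~Dimitrov, F.~Januszewski and A.~Raghuram, \emph{$L$-functions of $\GL(2n)$: $p$-adic properties and non-vanishing of twists}, Compos. Math. \textbf{156} (2020).

\bibitem[FMW]{FMW} B.~Feigon, K.~Martin and D.~Whitehouse, \emph{Periods and nonvanishing of central $L$-values for $\GL(2n)$}, Israel J. Math. \textbf{225} (2018).

\bibitem[FW]{FW} Z.~Feng and D.~Whitmore, \emph{Irreducibility of polarized automorphic Galois representations in infinitely many dimensions}, arXiv:2507.22631.

\bibitem[FJ]{FJ} S.~Friedberg and H.~Jacquet, \emph{Linear periods}, J. Reine Angew. Math. \textbf{443} (1993).

\bibitem[GQT]{GQT} W.~T.~Gan, Y.~Qiu and S.~Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. \textbf{198} (2014).

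\bibitem[Jan]{Jan} F.~Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, arXiv:1708.02616.

\bibitem[JST]{JST} D.~Jiang, B.~Sun and F.~Tian, \emph{Period relations for standard $L$-functions of symplectic type}, arXiv:1909.03476.

\bibitem[KV]{KV} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. \textbf{44} (1978).

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[KT]{KT} C.~Khare and J.~Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. \textbf{139} (2017).

\bibitem[Ki]{Ki} M.~Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. \textbf{153} (2003).

\bibitem[KN]{KN} D.~Kriz and A.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

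\bibitem[Lab]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.

\bibitem[Lan1]{Lan1} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.

\bibitem[Lan2]{Lan2} K.-W.~Lan, \emph{Comparison between analytic and algebraic constructions of toroidal compactifications of PEL-type Shimura varieties}, J. Reine Angew. Math. \textbf{664} (2012).

\bibitem[Lan3]{Lan3} K.-W.~Lan, \emph{Higher Koecher's principle}, Math. Res. Lett. \textbf{23} (2016).

\bibitem[Luo]{Luo} W.~Luo, \emph{Nonvanishing of $L$-functions for $\GL(n,\A_\Q)$}, Duke Math. J. \textbf{128} (2005).

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Diophantine stability}, Amer. J. Math. \textbf{140} (2018).

\bibitem[Mi]{Mi} A.~M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

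\bibitem[Mok]{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015).

\bibitem[NT]{NT} J.~Newton and J.~Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES \textbf{134} (2021).

\bibitem[Pan]{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[PT]{PT} S.~Patrikis and R.~Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. \textbf{151} (2015).

\bibitem[RY]{RY} M.~Radziwi\l\l\ and L.~Yang, \emph{Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions}, arXiv:2304.09171.

\bibitem[Ro]{Ro} D.~Rohrlich, \emph{Nonvanishing of $L$-functions for $\GL(2)$}, Invent. Math. \textbf{97} (1989).

\bibitem[Sch]{Sch} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

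\bibitem[SU]{SU} C.~Skinner and E.~Urban, \emph{Vanishing of $L$-functions and ranks of Selmer groups}, Proc. ICM 2006, Vol. II.

\bibitem[Wan]{Wan} X.~Wan, \emph{Iwasawa theory for $\U(r,s)$, Bloch--Kato conjecture and functional equation}, arXiv:1908.07205.

\bibitem[WE]{WE} C.~Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. \textbf{371} (2018).

\bibitem[Wi]{Wi} C.~Williams, \emph{On $p$-adic $L$-functions for symplectic representations of $\GL(N)$ over number fields}, arXiv:2305.07809.

\bibitem[Ya]{Ya} S.~Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. \textbf{196} (2014).

\end{thebibliography}

\end{document}
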